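\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lema}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem{ques}{Question}

\newcommand{\EC}{\widehat{\mathbb{C}}}
\newcommand{\MU}{\mathcal{U}}
\newcommand{\MR}{\mathcal{R}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\begin{document}

\title[Closest returns and buried points]{Closest returns, local connectivity and buried points of rational Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a rational map of degree $d\geq 2$. It is proved that if the closest returns of the recurrent critical orbits skip an annulus of definite modulus at arbitrarily small scales, then the Julia set of $f$ is locally connected whenever it is connected, and $f$ satisfies Makienko's conjecture on buried points. The modulus depends only on $d$. No growth of derivatives, puzzle or symmetry is assumed. In particular, if $f$ has only one recurrent critical point in its Julia set, then either conclusion can fail only when the closest returns of this point decay at most geometrically. Moreover, if $f$ satisfies the hypothesis and has no parabolic cycle, then Makienko's conjecture holds for all maps near $f$.
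\end{abstract}

\subjclass[2020]{Primary: 37F10; Secondary: 37F20}

\maketitle
\tableofcontents

\section{Introduction}

Let $f:\EC\to\EC$ be a rational map of degree $d\geq 2$, with Julia set $J(f)$ and Fatou set $F(f)$. A point or a component of $J(f)$ is \textit{buried} if it misses the boundary of every component of $F(f)$.

Much is known about this notion when $J(f)$ is disconnected. McMullen found the first buried components \cite{McM88}, and Qiao characterized the maps which have them \cite{Qia95}. Wang and Yang showed that a connected Julia set other than $\EC$ can be copied quasiconformally as a buried component exactly when there is no parabolic basin and no Siegel disk \cite{WY}. Recently Zeng proved that every wandering Julia component is buried or is a point \cite{Zen26}. For connected Julia sets the basic existence problem, which is recalled in \cite{WY}, is still open.

\begin{ques}[Makienko's conjecture]\label{ques-1}
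Is it true that $J(f)$ has buried points if and only if $f^{\circ 2}$ has no completely invariant Fatou component?
\end{ques}

The answer is yes for hyperbolic and subhyperbolic maps \cite{Mor97}, \cite{Mor00}, and when $J(f)$ is disconnected or locally connected \cite{Qia97}. Curry, Mayer, Meddaugh and Rogers proved that the Julia set of a counterexample is an indecomposable continuum \cite{CMMR09}. Question \ref{ques-1} thus leads to the problem of local connectivity.

There are two main approaches to that problem. The first applies to all rational maps but needs a form of expansion. It covers geometrically finite maps \cite{TY96}, maps with non-recurrent critical points \cite{CJY94}, and maps which are weakly hyperbolic or backward contracting \cite{Mih11}, \cite{Riv07}. The second allows strong recurrence but needs a puzzle, which is available for polynomials \cite{KvS09} and for special families such as cubic Newton maps \cite{Roe08}. No puzzle is known for a general rational map. Since Cremer points and certain infinite renormalizations do destroy local connectivity \cite{Mil06}, \cite{Sor00}, it is natural to ask:

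\begin{ques}\label{ques-2}
Which kinds of critical recurrence can produce a wild Julia set for an arbitrary rational map?
\end{ques}

\subsection{Statement of the main results}

Let $\omega(z)$ be the $\omega$-limit set of $z$. We denote by $\MR(f)$ the set of critical points $c\in J(f)$ which are \textit{recurrent}, i.e. $c\in\omega(c)$. The \textit{forward orbit} of $z$ is the sequence $(f^{\circ n}(z))_{n\geq 1}$, and $D(z,r)$ is the open spherical disk of center $z$ and radius $r$.

\begin{defi}
Let $c\in\MR(f)$ and $M>1$. A number $R>0$ is an \textit{$M$-gap} at $c$ if the following holds for every $c'\in\MR(f)$: if the forward orbit of $c'$ meets $D(c,R)$, then its first point in this disk lies in $D(c,R/M)$. We say that $c$ \textit{has $M$-gaps} if there are arbitrarily small $M$-gaps at $c$.
\end{defi}

Only first entries are restricted. Afterwards the orbits may fill the skipped annulus, and they may be dense in $J(f)$.

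\begin{thm}\label{thm-main}
For every $d\geq 2$ there is $M=M(d)$ with the following property. Let $f$ be a rational map of degree $d$, and suppose that for each $c\in\MR(f)$ the set $\omega(c)$ contains a point of $\MR(f)$ which has $M$-gaps. Then
\begin{enumerate}
\item[(a)] $f$ has no Cremer point and no rotation domain;
\item[(b)] $J(f)$ is locally connected if it is connected; and
\item[(c)] $J(f)$ has buried points if and only if $f^{\circ 2}$ has no completely invariant Fatou component.
\end{enumerate}
\end{thm}

Parabolic cycles are allowed, and nothing is required of the non-recurrent critical points. When there is a single recurrent critical point $c$, the hypothesis concerns only its \textit{closest returns}. These are the times $n_1<n_2<\cdots$ at which $\dist(f^{\circ n}(c),c)$, $n\geq1$, is smaller than at all earlier times.

\begin{cor}\label{cor-one}
Suppose that $\MR(f)=\{c\}$ and put $\delta_k=\dist(f^{\circ n_k}(c),c)$. If one of \textup{(a)}, \textup{(b)}, \textup{(c)} fails for $f$, then $\delta_{k+1}\geq\delta_k/M$ for all large $k$, and
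\begin{equation*}
\lim_{n\to\infty}\frac1n\log\dist(f^{\circ n}(c),c)=0.
\end{equation*}
\end{cor}

So very fast recurrence, which is usually excluded by assumption, forces the Julia set to be tame. The proof of (c) rests on a condition involving finitely many iterates, and this condition survives perturbation.

\begin{thm}\label{thm-stable}
If $f$ satisfies the hypothesis of Theorem \ref{thm-main} and has no parabolic cycle, then Makienko's conjecture holds for every rational map of degree $d$ near $f$. In particular, it holds on an open and dense subset of the support of the bifurcation measure.
\end{thm}

The nearby maps are unrestricted: they may have Cremer points, Siegel disks or any kind of recurrence.

These results do not settle Makienko's conjecture in full. The case left open is that of a recurrent critical point which is approached without gaps at all small scales. By the examples mentioned above, conclusions (a) and (b) can fail in that case.

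\subsection{The idea of the proofs}

The first step turns a gap at $c$ into a \textit{trap}. We prove that a pullback of a disk near $c$ has bounded degree until it falls into a much smaller disk about $c$. The difficulty is the lack of Koebe space: later returns of the critical orbits may lie anywhere, and there is no puzzle boundary to confine the pullbacks. We overcome it by an induction on all Whitney disks of $D(c,R)$ at once. The device of covering a doubled disk by Whitney disks is due to Ma\~n\'e \cite{Man93} (see also \cite{ST00}), who used it in the absence of recurrence. Here it is combined with an estimate relative to the distance from $c$, which holds because $c$ is not attracted to a cycle. Traps are a one-scale version of the backward contraction of Rivera-Letelier \cite{Riv07}. That a large ratio between consecutive scales improves the geometry is familiar for interval maps and puzzles \cite{Lyu94}.

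The second step produces a finite cover of $J(f)$ in which any two adjacent pullbacks of some fixed order lie in a single member. Pullbacks of finite covers are studied in \cite{HP09} for expanding maps. We do not require the pullbacks to shrink. Our condition still halves the length of a chain of small sets under lifting, and this controls the Fatou components.

\vskip0.2cm
\noindent\textbf{Notations.} All distances are spherical. We write $J=J(f)$, $f^n=f^{\circ n}$, and $2D=D(y,2s)$ for $D=D(y,s)$. A \textit{pullback of order $n\geq0$} of a connected set $S$ is a component of $f^{-n}(S)$. A \textit{backward sequence} of $S$ is a sequence $S_0=S,S_1,\dots,S_m$ in which $S_{l+1}$ is a component of $f^{-1}(S_l)$. We use Sullivan's theorem and the classification of periodic Fatou components freely, see \cite{Mil06}. The word attracting includes super-attracting.

\section{Contracting covers}\label{sec-cover}

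In this section $f$ is any rational map of degree at least two. We introduce the finite condition mentioned above and derive its topological consequences.

\subsection{Chains of links}

A \textit{petal set} $A$ is either empty, or a forward invariant union of closed petals, one for each attracting direction of each parabolic periodic point. Each petal is required to be the closure of $\{\re\Phi>0\}$, where the Fatou coordinate $\Phi$ conjugates the first return map to $w\mapsto w+1$ and maps a larger Jordan petal conformally onto $\{\re w>-2\}$. A nonempty petal set exists whenever $f$ has a parabolic cycle.

\begin{defi}
A \textit{contracting cover of mesh $\varepsilon$} consists of a finite family $\MU$ of open sets of diameter at most $\varepsilon$ which covers $J$, a petal set $A$ and an integer $k\geq1$, such that the following holds. If $O,O'\in\MU$, and $V$, $V'$ are intersecting components of $f^{-k}(\overline O\setminus A)$, $f^{-k}(\overline{O'}\setminus A)$ respectively, then $V\cup V'$ lies in a member of $\MU$.
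\end{defi}

Fix such a cover and let $\Omega$ be the union of its members. Let $G$ be an iterate of $f^k$ which fixes all periodic Fatou components. A \textit{link} is a connected open subset of $\EC\setminus A$ contained in a member of $\MU$. A \textit{chain} is a finite sequence of links in which consecutive links intersect. It \textit{joins} $z$ to a set $X$ if its first link contains $z$ and its last link meets $X$.

\begin{lema}[halving]\label{lema-half}
Let $V$ be a Fatou component and $z\in V$. If $G(z)$ is joined to $X$ by a chain of $m$ links in $G(V)$, then $z$ is joined to $G^{-1}(X)$ by a chain of at most $\lceil m/2\rceil$ links in $V$.
\end{lema}

\begin{proof}
Since $A$ is forward invariant, the definition shows that a component of the $f^k$-preimage of a link is a link, and that so is the union of two such components which intersect. Hence the same is true for $G$. Each component of the $G$-preimage of a link is mapped onto that link. So we can lift the chain link by link, starting at $z$, and then merge the lifted links in pairs.
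\end{proof}

An open set has \textit{property S} if for every $\delta>0$ it is a finite union of connected open sets of diameter less than $\delta$. Jordan domains have property S. The property passes to finite unions, to preimages under $f$, and to unions of components.

\subsection{The shape of the Fatou components}

\begin{prop}\label{prop-shape}
Suppose that $f$ has a contracting cover of mesh $\varepsilon$. Then
\begin{enumerate}
\item[(a)] each boundary component of a rotation domain has diameter at most $\varepsilon$;
\item[(b)] each attracting or parabolic periodic Fatou component is a finite union of connected sets of diameter at most $3\varepsilon$; and
\item[(c)] if $J$ is connected, then all but finitely many components of the attracting and parabolic basins have diameter at most $\varepsilon$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $U$ be a rotation domain and let $\gamma\subset U\cap\Omega$ be an invariant curve. By compactness, any two points of $\gamma$ are joined by a chain in $U$ of bounded length. The map $G$ is an automorphism of $U$ preserving $\gamma$. By repeated use of Lemma \ref{lema-half}, any two points of $\gamma$ lie in one link. Hence $\diam\gamma\leq\varepsilon$. Now let $\gamma$ tend to a boundary component of $U$.

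(b) Let $U$ be such a component, of period $p$. If $U$ contains a petal of $A$, put $\Pi_0=\{\re\Phi>-1/2\}$. Otherwise let $\Pi_0$ be a Jordan domain in $U$, a disk or a petal, which satisfies $f^p(\Pi_0)\subset\Pi_0$ and absorbs all orbits of $U$. The sets $\Pi_n=U\cap f^{-pn}(\Pi_0)$ increase to $U$ and have property S. The set $Q=\Pi_1\setminus A$ also has property S. Indeed, in the first case it consists of the strip $\{-3/2<\re\Phi<0\}$ and of some components of $f^{-p}(\Pi_0)$, and in the second case it is $\Pi_1$.

Since $U\setminus\Omega$ is compact, it lies in some $\Pi_N$. Then $\overline U\setminus\Pi_N$ is a compact subset of $\Omega$. Write $U\cap G^{-1}(\Pi_N)=\Pi_{N'}$. The set $\Pi_{N'}\setminus\Pi_N$ is covered by the sets $U\cap f^{-pn}(Q)$ with $N\leq n<N'$. They have property S and avoid $A$. Hence $\Pi_{N'}\setminus\Pi_N$ is covered by finitely many links in $U$ which meet it. From each of these links we follow a path in $U$ until it first reaches $\overline\Pi_N$. This path lies in $(U\cap\Omega)\setminus A$, so it is covered by finitely many links in $U$. Therefore there is $C_1$ such that each point of $\Pi_{N'}\setminus\Pi_N$ is joined to $\Pi_N$ by at most $C_1$ links in $U$.

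Put $C=2C_1+1$. We claim that
\begin{equation}\label{equ-chain}
\text{each } z\in U\setminus\Pi_N \text{ is joined to } \Pi_N \text{ by at most } C \text{ links in } U.
\end{equation}
We use induction on the time which the $G$-orbit of $z$ needs to enter $\Pi_N$. The case $G(z)\in\Pi_N$ has just been treated. Otherwise Lemma \ref{lema-half} joins $z$ to $\Pi_{N'}$ by at most $C_1+1$ links, and at most $C_1$ further links lead to $\Pi_N$. This proves \eqref{equ-chain}.

Take $i$ with $2^i\geq C$ and put $\Pi=U\cap G^{-i}(\Pi_N)$. By \eqref{equ-chain} and Lemma \ref{lema-half}, each point of $U\setminus\Pi$ lies in a link in $U$ which meets $\Pi$. Write $\Pi$ as a finite union of connected sets of diameter less than $\varepsilon$, and add to each of them all links in $U$ which meet it. This proves (b).

(c) Let $V\subset\Omega$ be a non-periodic component of an attracting or parabolic basin. Let $w(V)$ be the least number such that any two points of $V$ are joined by at most $w(V)$ links in $V$. We claim that $w(V)<\infty$. Choose $i$ such that $U=G^i(V)$ is periodic, and let $\Pi_N\subset U$ be as above. By \eqref{equ-chain}, each point of $V$ lies in $X=V\cap G^{-i}(\Pi_N)$ or is joined to $X$ by at most $C$ links in $V$. We have $\overline V\subset\Omega$ and $V\cap A=\emptyset$, and $X$ has property S. So $X$ is a finite union of links, and these can be connected by finitely many paths in $V$. The claim follows.

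Let $\mathcal V$ consist of the Fatou components which are periodic, or contain a critical point of $G$, or are not contained in $\Omega$, together with their images under iteration. This is a finite family. If $V\notin\mathcal V$ is a component of an attracting or parabolic basin, let $i\geq0$ be maximal such that $G^i(V)\notin\mathcal V$. There are only finitely many possibilities for $G^i(V)$, so $w(G^i(V))$ is bounded. Since $J$ is connected, all Fatou components are simply connected, and therefore $G^i$ is conformal on $V$. By Lemma \ref{lema-half} we have $w(V)=1$ when $i$ is large. Only finitely many $V$ correspond to each value of $i$.
\end{proof}

\subsection{The buried property and local connectivity}

\begin{prop}\label{prop-buried}
If $f$ has a contracting cover of mesh less than $\diam J$, then Makienko's conjecture holds for $f$.
\end{prop}

\begin{proof}
The boundary of a completely invariant component of $F(f^{2})$ is $J$, so such a component excludes buried points. Suppose that there is neither such a component nor a buried point. By \cite{CMMR09}, $J$ is an indecomposable continuum. Thus every subcontinuum with nonempty interior in $J$ equals $J$. Moreover, the boundary of each Fatou component is a continuum.

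By Baire's theorem some Fatou component has boundary $J$, and hence so does a periodic component $U$. By Proposition \ref{prop-shape}(a), $U$ is attracting or parabolic. If $V$ is a component with $f^n(V)=U$, then $f^n(\partial V)=J$. Since $f^n$ is a local homeomorphism of $J$ outside a finite set, Baire's theorem shows that $\partial V$ has interior in $J$. So $\partial V=J$.

There are infinitely many such components $V$. Otherwise they would be permuted by $f$, and each would be completely invariant under a common iterate. A rational map has at most two completely invariant components, so $U$ would be completely invariant under $f^2$. We have now contradicted Proposition \ref{prop-shape}(c).
\end{proof}

\begin{prop}\label{prop-lc}
If $f$ has contracting covers of arbitrarily small mesh, then it has no rotation domain, and $J$ is locally connected if it is connected.
\end{prop}

\begin{proof}
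The first statement follows from Proposition \ref{prop-shape}(a). Let $J\neq\EC$ be connected. By Proposition \ref{prop-shape}(b), all periodic Fatou components have property S, and hence all Fatou components do. By Proposition \ref{prop-shape}(c), only finitely many of them have diameter greater than a given $\varepsilon>0$. We apply two classical results \cite[Chapter VI, \S4]{Why42}. A simply connected domain with property S has locally connected boundary. A continuum in $\EC$ is locally connected if its complementary components have locally connected boundaries and their diameters tend to zero.
\end{proof}

\section{From a gap to a trap}\label{sec-trap}

\subsection{Regular pullbacks}

Put $\Delta=2^{2d-2}$. If $W_0,\dots,W_m$ is a backward sequence of simply connected domains, and each critical point lies in at most one of $W_1,\dots,W_m$, then $f^m:W_m\to W_0$ has degree at most $\Delta$. Fix $\delta_0\in(0,1/10)$ so small that a simply connected domain of diameter at most $\delta_0$ contains at most one critical value, and all components of its preimage have diameter at most $1/10$. These components are then simply connected.

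A pullback $E$ of order $n$ of a disk $D$ is called \textit{regular} if the component $W$ of $f^{-n}(2D)$ containing $E$ is simply connected, $\diam W\leq 1/10$, and $f^n:W\to2D$ has degree at most $\Delta$. The next lemma is standard.

\begin{lema}\label{lema-regular}
There is $K=K(d)\geq1$ such that the following hold for regular pullbacks $E$ of disks $D=D(y,s)$ with $s\leq\delta_0$.
\begin{enumerate}
\item[(a)] $W\supset D(z,\diam(E)/K)$ for every $z\in E$.
\item[(b)] Let $X$ be a compact set containing no attracting or parabolic periodic point. For every $\varepsilon>0$ there is $\delta>0$ such that $\diam E<\varepsilon$ whenever $y\in X$ and $s\leq\delta$.
\item[(c)] If $D$ is fixed and meets $J$, then $\diam E\to0$ uniformly as the order of $E$ tends to infinity.
\end{enumerate}
\end{lema}

\begin{proof}
The hyperbolic diameter of $E$ in $W$ is bounded in terms of $\Delta$ \cite[\S2]{CJY94}. So (a) follows from Koebe's theorem. If (b) fails, then by (a) there is a disk on which a sequence $f^{n_i}$, with $n_i\to\infty$, converges to a constant in $X$. This disk lies in $F(f)$, and the constant is an attracting or parabolic periodic point, a contradiction. If (c) fails, we apply (a) at points of $E\cap J$. We obtain a disk meeting $J$ which infinitely many iterates map into $2D$, and this is impossible.
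\end{proof}

Let $N$ be a small open disk. A disk $D(y,s)$ is \textit{admissible in $N$} if $D(y,4s)\subset N$. In that case $D(y,2s)$ is covered by $C_0$ disks of radius $s/2$ centered in $D(y,2s)$, where $C_0$ is an absolute constant. They are again admissible, and they meet $D(y,2s)$ in connected sets. With $L=C_0\Delta$ we obtain:

\begin{lema}\label{lema-whitney}
Let $D$ be admissible in $N$, and let $W$ be a pullback of $2D$ of order $n$ and of degree at most $\Delta$. Then $W$ is covered by at most $L$ pullbacks of order $n$ of admissible disks, each of which meets $W$.\qed
\end{lema}

We now fix the constant $M=M(d)\geq64$ of Theorem \ref{thm-main}, so large that
\begin{equation}\label{equ-const}
\eta:=\frac{16K}{\sqrt M}\quad\text{and}\quad\rho:=(2K+2)^L\eta\quad\text{satisfy}\quad(4K+3)\rho\leq\frac18 .
\end{equation}

\subsection{Pullbacks near a critical point}

\begin{prop}[the trap]\label{prop-trap}
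Let $c\in\MR(f)$ and $\varepsilon>0$. Let $R$ be a sufficiently small $M$-gap at $c$ and put $N=D(c,R)$. If $E_0,\dots,E_m$, $m\geq1$, is a backward sequence of a disk which is admissible in $N$, then
\begin{enumerate}
\item[(a)] $\diam E_m<\varepsilon$;
\item[(b)] $\diam E_m\leq2K\dist(E_m,c)+\eta R$; and
\item[(c)] either $E_m$ is regular, or $E_i\subset D(c,\rho R)$ for some $1\leq i<m$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $L\varepsilon\leq\delta_0$, and that the forward orbit of each non-recurrent critical point $c'$ stays at distance greater than $L\varepsilon$ from $c'$. We take $R<\varepsilon$ so small that $\overline N$ contains no attracting or parabolic periodic point, and that all regular pullbacks of admissible disks have diameter less than $\varepsilon$. This is possible by Lemma \ref{lema-regular}(b). We also take $R$ so small that the metric on $N$ is almost Euclidean.

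Let $Y$ be the set of first entry points into $N$ of the forward orbits of the points of $\MR(f)$. By assumption $Y\subset D(c,R/M)$. Let $n\geq1$ be the first time at which $f^n(c)\in N$, so that $f^n(c)\in Y$.

We prove the three statements together by induction on $m$, for all admissible disks at once. Let $W_l\supset E_l$ be the corresponding backward sequence of $W_0=2E_0$. Let $i$ be the least index in $\{1,\dots,m\}$ such that $W_i\cap Y\neq\emptyset$, and put $i=\infty$ if there is none.

\medskip
\noindent\textit{Step 1. If $l\leq\min\{i,m\}$, then $E_l$ is regular. If also $l<m$, then $\diam W_l\leq L\varepsilon$.}

This is clear for $l=0$. Suppose that it holds for all indices less than $l$. By the choice of $\delta_0$, the domain $W_l$ is simply connected and $\diam W_l\leq1/10$. Assume that a critical point $c'$ lies in $W_a$ and in $W_b$, where $1\leq a<b\leq l$. Then $c'$ and $f^{b-a}(c')$ both lie in $W_a$, whose diameter is at most $L\varepsilon$. So $c'$ is recurrent. It is not periodic, because $f^a(c')\in N$. Hence $c'\in\MR(f)$, and its forward orbit enters $N$ for the first time at some time $t\leq a$. But then $W_{b-t}$ contains $f^t(c')\in Y$ and $1\leq b-t<i$, which contradicts the choice of $i$. Therefore $f^l:W_l\to W_0$ has degree at most $\Delta$, and $E_l$ is regular. If $l<m$, then Lemma \ref{lema-whitney} and statement (a) for the order $l$ give $\diam W_l\leq L\varepsilon$.

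\medskip
\noindent\textit{Step 2. The case $m\leq i$.}

By Step 1, $E_m$ is regular, so (a) and (c) hold. To prove (b), suppose that $\diam E_m>2K\dist(E_m,c)$. By Lemma \ref{lema-regular}(a),
\begin{equation*}
W_m\supset D(c,t),\quad\text{where } t=\diam(E_m)/(2K).
\end{equation*}
In particular $f^m(c)\in N$, so $m\geq n$. If $m>n$, then $W_{m-n}$ contains $f^n(c)\in Y$ and $1\leq m-n<i$, which is impossible. Hence $m=n$.

Thus $f^n$ maps $D(c,t)$ into $D(c,R)$, has a critical point at $c$, and sends $c$ into $D(c,R/M)$. Assume that $t\geq t_0:=8R/\sqrt M$. In an almost isometric coordinate with $c=0$, the Schwarz lemma gives, for $|z|\leq2R/M$,
\begin{equation*}
|f^n(z)|\leq\frac RM+2R\,\frac{|z|^2}{t_0^2}\leq\frac RM+\frac R{8M},
\end{equation*}
up to a factor as close to $1$ as we wish. So $f^n$ maps $D(c,2R/M)$ into itself, which contradicts $c\in J$. Therefore $t<t_0$, that is, $\diam E_m<\eta R$. This proves (b).

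\medskip
\noindent\textit{Step 3. The case $i<m$.}

By Step 1 and Lemma \ref{lema-whitney}, the connected set $W_i$ is covered by at most $L$ pullbacks of order $i$ of admissible disks. They satisfy (b) by induction. So if one of them meets $D(c,r)$, where $r\geq\eta R$, then it lies in $D(c,(2K+2)r)$. Since $W_i$ meets $Y\subset D(c,\eta R)$, it follows that
\begin{equation*}
E_i\subset W_i\subset D\big(c,(2K+2)^L\eta R\big)=D(c,\rho R).
\end{equation*}
This proves (c). The disk $D(c,\rho R)$ is admissible, and $E_m$ lies in one of its pullbacks of order $m-i$, where $1\leq m-i<m$. This pullback satisfies (a) and (b) by induction, and both inequalities pass to subsets.
\end{proof}

\subsection{Pullbacks near the other points}\label{subsec-other}

From now on $f$ satisfies the hypothesis of Theorem \ref{thm-main}. Choose a minimal collection $c_1,\dots,c_r\in\MR(f)$ of points with $M$-gaps such that $\omega(c)$ contains one of them for every $c\in\MR(f)$. It is empty if $\MR(f)=\emptyset$. By minimality $c_j\notin\omega(c_l)$ for $j\neq l$.

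Fix $\varepsilon>0$ and choose an $M$-gap $R_j$ at each $c_j$ for which Proposition \ref{prop-trap} holds. We take these gaps so small that the disks $N_j=D(c_j,R_j)$ are pairwise disjoint and $N_j\cap\omega(c_l)=\emptyset$ for $j\neq l$. Note that $\omega(c_l)$ contains $c_l$ and its forward orbit. We define
\begin{equation*}
D_j=D(c_j,\rho R_j)\ \subset\ B_j=D(c_j,2\rho R_j)\ \subset\ C_j=D(c_j,R_j/8).
\end{equation*}
These disks and $2C_j$ are admissible in $N_j$.

\begin{lema}\label{lema-nest}
Every pullback of $B_l$ is contained in a regular pullback of $B_l$. If it meets $B_j$, then it is contained in $C_j$.
\end{lema}

\begin{proof}
The first statement follows from Proposition \ref{prop-trap}(c) by induction on the order. For the second we may therefore consider a regular pullback $E$ of $B_l$ which meets $B_j$. If its order is zero, then $E=B_j$. Otherwise
\begin{equation*}
\diam E\leq2K\dist(E,c_j)+\eta R_j .
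\end{equation*}
For $l=j$ this is Proposition \ref{prop-trap}(b). For $l\neq j$ it follows from Lemma \ref{lema-regular}(a), since no pullback of $2B_l$ contains $c_j$. Hence $E\subset D(c_j,(4K+3)\rho R_j)\subset C_j$ by \eqref{equ-const}.
\end{proof}

\begin{prop}\label{prop-other}
Let $x\in J$ be a point which is not a parabolic periodic point. Then there is a disk $O_x$ centered at $x$ such that every pullback of $O_x$ is regular or is contained in a pullback of some $B_j$.
\end{prop}

\begin{proof}
Put $D_*=\bigcup_jD_j$. For a non-periodic critical point $c'$, let $t(c')\in[1,\infty]$ be the first time at which its forward orbit enters $D_*$. This time is finite if $c'$ is recurrent. So we can choose $\varepsilon'\in(0,\delta_0/L)$ with the following two properties:
\begin{enumerate}
\item[(i)] $\dist(f^t(c'),c')>L\varepsilon'$ for all such $c'$ and all $1\leq t<t(c')$;
\item[(ii)] if $\diam S\leq L\varepsilon'$, then $S$ and the components of $f^{-1}(S)$ have diameter less than $\rho R_j$ for all $j$.
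\end{enumerate}
By Lemma \ref{lema-regular}(b) there is $\delta\in(0,\varepsilon')$ such that, for $y\in B_j$, the disk $D(y,\delta)$ is admissible in $N_j$ and its regular pullbacks have diameter less than $\varepsilon'$. By the same lemma there is a disk $N=D(x,s)$, with $s<\delta$ and with no attracting or parabolic periodic point in its closure, such that all regular pullbacks of its admissible disks have diameter less than $\delta$.

Let $E_0,\dots,E_m$ be a backward sequence of a disk admissible in $N$, and let $W_l\supset E_l$ be the sequence of $2E_0$. Let $i\geq0$ be the least index such that $W_i$ meets $D_*$, and put $i=\infty$ if there is none. We prove the following statements by induction on $m$, for all admissible disks at once:
\begin{enumerate}
\item[(1)] $E_l$ is regular for $l\leq\min\{i,m\}$, and if $i\leq m$, then $E_i\subset B_j$ for some $j$;
\item[(2)] if none of $E_0,\dots,E_{m-1}$ is contained in $D_*$, then $\diam E_m<\varepsilon'$.
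\end{enumerate}
They are clear for $m=0$.

For (1) we argue by induction on $l$. Let $1\leq l\leq\min\{i,m\}$ and let $a<l$. Then $E_a$ is regular, so $W_a$ is covered by $L$ pullbacks as in Lemma \ref{lema-whitney}. Each earlier member of the backward sequence of such a pullback meets one of $W_0,\dots,W_{a-1}$, and so is not contained in $D_*$. By (2) for the order $a<m$, we get $\diam W_a\leq L\varepsilon'$. Hence $W_l$ is simply connected and $\diam W_l\leq1/10$.

Assume that a critical point $c'$ lies in $W_a\cap W_b$, where $1\leq a<b\leq l$. It is not periodic, since $f^a(c')\in N$. As $c'$ and $f^{b-a}(c')$ lie in $W_a$, property (i) gives $t(c')\leq b-a$. Then $W_{b-t(c')}$ meets $D_*$, although $b-t(c')<i$. This contradiction shows that $E_l$ is regular. If $i\leq m$, then $W_i$ meets some $D_j$ and has diameter less than $\rho R_j$ by (ii). So $E_i\subset B_j$, and (1) is proved.

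If $m\leq i$, then (2) follows from (1). Let $i<m$. Then $E_i\subset B_j$ and $\diam E_i<\delta$, so $E_i\subset D(y,\delta)$ for some $y\in B_j$. Consider the backward sequence of $D(y,\delta)$ whose members contain $E_i,\dots,E_m$. By the assumption in (2), only its last member can be contained in $D_j$. By Proposition \ref{prop-trap}(c) this last member is regular. Hence $\diam E_m<\varepsilon'$.

The proposition follows from (1) with $O_x=D(x,s/4)$.
\end{proof}

\section{From traps to contracting covers}\label{sec-proof}

We keep the choices made in \S\ref{subsec-other}. Let $A$ be a petal set, which is nonempty exactly when $f$ has a parabolic cycle.

\subsection{Construction of the cover}

We call an open set $O$ \textit{tame} if for every $\delta>0$ and all sufficiently large $n$, each component of $f^{-n}(\overline O\setminus A)$ is contained in a pullback of some $B_j$, or in a set of diameter less than $\delta$ which meets $J$.

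\begin{lema}\label{lema-tame}
Every pullback of $C_j$ is tame, and every point of $J$ has arbitrarily small tame neighborhoods.
\end{lema}

\begin{proof}
The closure of a pullback of $C_j$ lies in a pullback of $2C_j$. So the first statement follows from Proposition \ref{prop-trap}(c) and Lemma \ref{lema-regular}(c). If $x\in J$ is not a parabolic periodic point, then every open set $O$ with $\overline O\subset O_x$ is tame, by Proposition \ref{prop-other} and Lemma \ref{lema-regular}(c).

Let $x$ belong to a parabolic cycle $Z$. Choose small disks about the points of $Z$ such that each component of their preimage either is the image under the local inverse branch along $Z$, or lies in $O_{x'}$ for some $x'\in f^{-1}(Z)\setminus Z$. If $O$ is a small disk about $x$, then $\overline O\setminus A$ lies in the repelling petals. By the Leau--Fatou flower theorem, its images under the local inverse branches stay in the chosen disks and converge uniformly to $Z$.

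A component of $f^{-n}(\overline O\setminus A)$ is obtained by following the local branches for $a\leq n$ steps and then, if $a<n$, entering some $O_{x'}$. If $n-a$ exceeds a bound depending on $\delta$, we conclude by Proposition \ref{prop-other} and Lemma \ref{lema-regular}(c). Otherwise $a\to\infty$ as $n\to\infty$. In this case the component lies in a pullback of bounded order of an arbitrarily small disk about a point of $Z$, and such a pullback is small and meets $J$.
\end{proof}

\begin{prop}\label{prop-cover}
The map $f$ has a contracting cover of mesh $\varepsilon$ with petal set $A$.
\end{prop}

\begin{proof}
Let $\MU_0$ be a finite cover of $J$ by tame sets of diameter less than $\varepsilon$. Choose $\delta>0$, with $\delta<\rho R_j$ for all $j$, such that every set of diameter less than $2\delta$ which meets $J$ lies in a member of $\MU_0$. By Lemma \ref{lema-regular}(c) there is $m$ such that all regular pullbacks of the disks $B_j$ of order greater than $m$ have diameter less than $\delta$. Let $\MU$ consist of the members of $\MU_0$ and of all pullbacks of order at most $m$ of the disks $C_j$. Its members are tame, and they have diameter at most $\varepsilon$ by Proposition \ref{prop-trap}(a).

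Choose $n_0$ such that the alternative in the definition of tameness holds for this $\delta$, all members of $\MU$ and all $n\geq n_0$. Put $k=n_0+m$. Let $V$ and $V'$ be intersecting components of $f^{-k}(\overline O\setminus A)$ and $f^{-k}(\overline{O'}\setminus A)$, where $O,O'\in\MU$. By the first statement of Lemma \ref{lema-nest}, each of them lies in a set of diameter less than $\delta$ which meets $J$, or in a pullback of some $B_j$ of order at most $m$. If the first alternative holds for both, then $V\cup V'$ lies in a member of $\MU_0$.

Otherwise we may assume that $f^a(V)\subset B_j$ for some $a\leq m$ and some $j$. Then $f^a(V')$ is a connected subset of $f^{-(k-a)}(\overline{O'}\setminus A)$ which meets $B_j$, and $k-a\geq n_0$. So it has diameter less than $\delta<\rho R_j$, or it lies in a pullback of some $B_l$ which meets $B_j$. In both cases $f^a(V')\subset C_j$, in the second by Lemma \ref{lema-nest}. Hence the connected set $V\cup V'$ lies in a pullback of $C_j$ of order $a$, which is a member of $\MU$.
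\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Since $\varepsilon>0$ was arbitrary, Propositions \ref{prop-cover}, \ref{prop-buried} and \ref{prop-lc} give (b), (c) and the absence of rotation domains.

Let $x\in J$ be a periodic point which is not parabolic. Choose the gaps so small that the disks $B_j$ miss the cycle of $x$. The pullbacks $E_n$ of $O_x$ along this cycle are not contained in pullbacks of the $B_j$. By Proposition \ref{prop-other} they are regular, so their diameters tend to zero. In particular, they contain no critical point when $n$ is large. Hence there are multiples $a<b$ of the period such that $\overline{E}_b\subset E_a$ and $f^{b-a}:E_b\to E_a$ is a conformal map between simply connected domains. By the Schwarz lemma, $x$ is repelling.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-one}]
If $\delta_{k+1}<\delta_k/M$, then $R=\delta_k$ is an $M$-gap at $c$. By Theorem \ref{thm-main} this happens only finitely often. So $\delta_k\geq CM^{-k}$ for some $C>0$.

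We have $n_{k+1}-n_k\to\infty$. Indeed, if this difference were equal to $q$ infinitely often, then $f^q(c)=c$ by continuity, which is impossible for a critical point in $J$. Thus $k/n_k\to0$. For $n_k\leq n<n_{k+1}$ we have $\dist(f^n(c),c)\geq\delta_k\geq CM^{-k}$, and the second statement follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-stable}]
By Proposition \ref{prop-cover}, $f$ has a contracting cover $\MU$ of mesh $\varepsilon<\diam J(f)$ with $A=\emptyset$. Let $k$ be its order and $\Omega$ the union of its members. We show that it is a contracting cover for every $g$ near $f$.

The map $f$ has no parabolic cycle and no rotation domain. So the compact set $\EC\setminus\Omega$ lies in attracting basins, and hence $J(g)\subset\Omega$ for $g$ near $f$. Since repelling cycles persist, we also have $\diam J(g)>\varepsilon$.

Suppose that $g_n\to f$, and that $V_n$, $V_n'$ are intersecting components of $g_n^{-k}(\overline O)$, $g_n^{-k}(\overline{O'})$ whose union lies in no member of $\MU$. Passing to a subsequence, we may assume that $O,O'\in\MU$ are fixed and that $V_n$, $V_n'$ converge in the Hausdorff metric. The limits are intersecting connected subsets of $f^{-k}(\overline O)$ and $f^{-k}(\overline{O'})$. So their union lies in a member of $\MU$. This member is open, and therefore it contains $V_n\cup V_n'$ for large $n$, a contradiction. Proposition \ref{prop-buried} now applies to all $g$ near $f$.

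Finally, strictly post-critically finite maps have no recurrent critical point and no parabolic cycle, and they form a dense subset of the support of the bifurcation measure \cite{BE09}.
\end{proof}

\end{document}
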